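\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\hat{\mathcal{A}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\geo}{^{\mathrm{geo}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathrm{TT}}

\title{Collisions of zeros and the connectivity of isoperiodic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
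\keywords{Isoperiodic foliation, meromorphic differential, Torelli group, partially multiplicative quandle, arc complex.}
\subjclass[2020]{30F30, 32G15, 55R80, 57K20}

\begin{document}
\begin{abstract}
We study the space of Teichm\"uller-marked meromorphic differentials with prescribed pole orders and prescribed periods. When the period homomorphism is injective, we prove that this space is connected in genus $g\ge4$, for any number of poles of any orders. When the periods are also real, we prove that it is $k$-connected for $g\ge10(k+1)(k+2)$. In particular, in large genus a generic isoperiodic leaf of real-normalised differentials has a Torelli group as fundamental group. The proofs use weighted arc systems, in which the zeros collide and split in a way that parallels Bianchi's geodesic partial product.
\end{abstract}
\maketitle

\section{Introduction}
This article is about the topology of \emph{isoperiodic spaces}. Fix a surface $S$ of genus $g$ with at least one pole, an order for each pole, and a cohomology class $p$ on the complement of the poles. The isoperiodic space $F(S,p)$ consists of all Riemann surfaces marked by $S$ and endowed with a meromorphic differential having these poles and these periods; the zeros are unconstrained (Definition \ref{defn:F}). The components of the spaces $F(S,p)$ cover the leaves of the isoperiodic foliation. We address two questions:
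\begin{itemize}
\item is $F(S,p)$ connected?
\item how close is a leaf to a classifying space for the stabiliser of $p$ in the mapping class group?
\end{itemize}
The first question has been answered, with homological markings in place of Teichm\"uller markings, for simple poles and for a single double pole (Subsection \ref{subsec:history}). To our knowledge it was open for general pole orders, and the second was open in large genus for every type of poles. We answer the first for generic periods and $g\ge4$, and the second for generic real periods in a range of degrees growing with $g$.

Our starting point is Bianchi's theory of Hurwitz spaces with monodromies in a \emph{partially multiplicative quandle} (PMQ) \cite{Bianchi1}. In the PMQ $\fS_m\geo$ the product of two permutations is defined when their word lengths in transpositions add up. This is the rule for branch points to collide without pinching the cover, and admitting such collisions gives a space whose cells and faces are described by products and factorisations. The zeros of a differential are the branch points of its multivalued primitive, so they obey the same rule. Our proofs work with arc systems. We make zeros collide to obtain a polyhedral model of $F(S,p)$, and we cut along arcs to cover this model by models for simpler surfaces.

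\subsection{Statement of results}
We call $p$ \emph{injective} if it is injective on the first integral homology of the complement of the poles. This condition excludes countably many hyperplanes. We write $d$ for the sum, over all poles, of the order minus one. The following is Theorem \ref{thm:connected}.

\begin{athm}\label{thm:A}
Let $p$ be an injective complex period class. If $g\ge4$, or if $d\ge6$, then $F(S,p)$ is connected.
\end{athm}

Differentials with real periods are called \emph{real-normalised}. For these we can go beyond $\pi_0$. The following combines Proposition \ref{prop:larged} and Theorem \ref{thm:high}.

\begin{athm}\label{thm:B}
Let $a$ be an injective real period class and let $k\ge0$. If $g\ge10(k+1)(k+2)$, or if $d\ge6k+6$, then $F(S,a)$ is $k$-connected.
\end{athm}

The genus bounds do not depend on the poles. Let $\cI(S)$ be the Torelli group of $S$, i.e.\ the group of mapping classes acting trivially on the homology of the complement of the poles. It is the stabiliser of every injective $p$. The following is proved in Subsection \ref{subsec:leaves}.

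\begin{acor}\label{cor:C}
Let $p$ be injective and $g\ge4$. Then $L=F(S,p)/\cI(S)$ is a single leaf, and its monodromy $\pi_1(L)\to\cI(S)$ is surjective. If $p$ is real and $g\ge10(k+1)(k+2)$, then $H_i(L;\Z)\cong H_i(\cI(S);\Z)$ for $i\le k$. If $p$ is real and $g\ge60$, then $\pi_1(L)\cong\cI(S)$.
\end{acor}

We do not treat holomorphic differentials or non-injective periods, and Theorem \ref{thm:B} is proved for real periods only. Appendix \ref{sec:appendix} explains these restrictions.

\subsection{Outline of the article}
In Section \ref{sec:model} we define isoperiodic spaces and replace them by spaces of weighted arc systems.

In Section \ref{sec:factors} we split factors off the zeros, and show that a long enough list of factors can be rearranged into small handles.

In Section \ref{sec:resolutions} we prove that the first possibly non-zero homotopy group is generated by spheres along which one factor stays fixed.

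In Section \ref{sec:handles} we prove that a $k$-sphere along which $k+2$ handles stay fixed is null-homotopic.

In Section \ref{sec:proofs} we deduce the main theorems.

\subsection{Motivation}
For $p=0$ an isoperiodic space is a covering of a Hurwitz space with monodromies in $\fS_d\geo$. Bianchi \cite{Bianchi4} showed by Riemann--Roch that such a Hurwitz space is homotopy equivalent to a moduli space of curves when $d$ is large compared with $g$: the lower order terms at the poles can correct any error in the periods. For a fixed $d$ and large $g$ there are too few such terms. The point of this article is that irrational periods provide a substitute. A handle can be deformed until it contains a very thin cylinder, which behaves like a simple pole with very small residue. Carrying this pole along a long path corrects the periods.

\subsection{A brief history of isoperiodic spaces}\label{subsec:history}
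For holomorphic differentials, McMullen \cite{McMullen} described the leaves in genus two, and Calsamiglia, Deroin and Francaviglia \cite{CDF} proved that the fibres of the period map on homologically marked curves are connected, with explicit exceptions. See \cite{Faraco} for a recent survey.

The foliation on real-normalised differentials was introduced by Grushevsky and Krichever \cite{GK}. Krichever, Lando and Skripchenko \cite{KLS} modelled its leaves by chord diagrams in the case of one double pole, and proved connectedness for rationally independent periods. Two simple poles were treated by Calsamiglia and Deroin \cite{CD}, more simple poles by Arzhakova, Calsamiglia and Deroin \cite{ACD}, and one double pole in genus one by Faraco, Tahar and Zhang \cite{FTZ}. These connectedness results use homological markings. They cover small genera, and several of them cover non-injective periods, so in these respects they are not contained in Theorem \ref{thm:A}.

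Several of our tools have predecessors. The model of Section \ref{sec:model} is a relative of B\"odigheimer's slit model \cite{Boedigheimer}, of the diagrams of \cite{KLS}, and of the complex of cycles \cite{BBM}; sliding chords to run the Euclidean algorithm is in the spirit of \cite{KLS}. Resolving a Hurwitz space by removing branch points is the method of \cite{EVW}. The colouring argument in Section \ref{sec:handles} goes back to Kolmogorov and Ostrand \cite{Ostrand}.

\part{A combinatorial model}
\section{Isoperiodic spaces and weighted arc systems}\label{sec:model}
\subsection{Basic definitions}
\begin{defn}
A \emph{marked surface} $S$ is a compact, connected, oriented surface with finitely many interior \emph{punctures}, and with a positive even number of marked points on each boundary circle, called alternately \emph{sources} and \emph{sinks}. A puncture is a \emph{pole} of order $1$, and a boundary circle with $2d_i$ marked points is a \emph{pole} of order $d_i+1$. We require at least one pole.

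Let $S^\circ$ be the complement of the poles. A \emph{period class} is a class $p\in H^1(S^\circ;\C)$ that is non-zero on the loop around each puncture. A \emph{real pair} $(S,a)$ is a marked surface with a real, injective period class $a$. In a real pair, the \emph{flux} of a puncture is the period of the clockwise loop around it. The puncture is a \emph{source} if its flux is positive, and a \emph{sink} otherwise.
\end{defn}

\begin{nota}
We write $g$ for the genus, $n$ for the number of poles, $n_\partial$ for the number of boundary circles, and $d=\sum d_i$. For a real pair, $s=s(S)$ is the number of sources and $b=b(S)$ is the number of poles containing a source; thus $1\le s\le d+b$. The closed surface obtained by collapsing each boundary circle is $\Sigma$. The disc with two marked points and the sphere with two punctures are called \emph{sporadic}.
\end{nota}

The \emph{vertical leaves} of a differential $\omega$ are the curves along which $\omega$ is imaginary. They are oriented upwards, so that $\operatorname{Im}\omega>0$. At a pole of order $d_i+1\ge2$ they leave along $d_i$ directions and arrive along $d_i$ directions.

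\begin{defn}\label{defn:F}
A \emph{marked differential} consists of a closed Riemann surface $X$, a meromorphic $1$-form $\omega$, and an isotopy class of orientation-preserving homeomorphisms from $S$ to the real oriented blow-up of $X$ at the poles of order $\ge2$. The punctures must correspond to the simple poles, and the sources and sinks on $\partial S$ to the directions along which the vertical leaves leave and arrive. The space $F(S,p)$ consists of the marked differentials with $[\omega]=p$, up to isomorphism.
\end{defn}

Let $\cT(S)$ be the Teichm\"uller space of curves with a marked point for each pole and a tangent direction for each boundary circle; it is contractible. We topologise marked differentials as a subset of a vector bundle over $\cT(S)$. The condition on directions says that each leading coefficient lies on a prescribed open ray. Forgetting the directions maps $F(S,p)$ onto the isoperiodic space over the usual Teichm\"uller space, so Theorem \ref{thm:A} also holds there.

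\begin{lem}\label{lem:E}
Let $(S,a)$ be a real pair with $g\ge1$. Let $E$ be the space of marked differentials whose periods are real and agree with $a$ on the loops around the poles. Then $E$ is a contractible manifold, and
\[
\delta\colon E\to H^1(\Sigma;\R),\qquad\omega\mapsto[\omega]-a,
\]
is a submersion with $\delta^{-1}(0)=F(S,a)$.
\end{lem}
\begin{proof}
A real-normalised differential is determined by its principal parts. These are arbitrary, as long as the residues are imaginary and have sum zero. Hence $E\to\cT(S)$ is a bundle with convex fibres. The stratum through a point of $E$ has relative periods as local coordinates \cite{Boissy}. Varying them by a real class that lifts a given $w\in H^1(\Sigma;\R)$ produces a curve in $E$ along which $\delta$ has derivative $w$.
\end{proof}

The next lemma is Bianchi's argument for $p=0$ \cite{Bianchi4}, which applies to any periods.

\begin{lem}\label{lem:RR}
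If $d-n_\partial\ge2g-1$, then $F(S,p)$ is contractible. This includes all cases with $g=0$.
\end{lem}
\begin{proof}
Fix $X\in\cT(S)$, the residues, and the leading coefficients at the poles $q_i$ of order $d_i+1\ge2$. The differentials with these data form an affine space over the space of residueless forms with poles of order $\le d_i$ at $q_i$. The period map from the latter to $H^1(X;\C)$ has cokernel $H^1(X,\mathcal O(\sum(d_i-1)q_i))$. This vanishes, because the divisor has degree $d-n_\partial\ge2g-1$. So $F(S,p)$ is an affine bundle over $\cT(S)\times\R_{>0}^{n_\partial}$.

If $g=0$ and $n\le2$ we must also divide by automorphisms. For two punctures the result is a point. In the other cases the automorphism group is contractible and acts freely and properly, except for the form $dz$, where the result is again a point.
\end{proof}

\subsection{Weighted arc systems}
Let $(S,a)$ be a real pair. \emph{Arcs} are embedded, have their ends at marked points or punctures, and are taken up to isotopy. They are not isotopic to a point or to a boundary segment between consecutive marked points. A \emph{system} is a set of arcs that can be drawn with disjoint interiors. An oriented arc $\alpha$ has a class $[\alpha]\in H^1(S^\circ;\Z)$, counting crossings from its left to its right.

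\begin{defn}
The space $\cA(S)=\cA(S,a)$ consists of the formal sums $\mu=\sum w_i\alpha_i$, where $\{\alpha_i\}$ is a system of arcs going from sources to sinks, $w_i>0$, and $\sum w_i[\alpha_i]=a$. An arc is dropped when its weight reaches $0$. The \emph{regions} of $\mu$ are the pieces obtained by cutting $S$ along the $\alpha_i$.
\end{defn}

\begin{lem}\label{lem:fill}
Every region is a polygon whose $2m$ corners are alternately sources and sinks. If $S$ is not sporadic, then $m\ge2$.
\end{lem}
\begin{proof}
Let $c\subset S^\circ$ be a simple closed curve inside a region. Then $a(c)=0$, so $c$ is null-homologous and bounds a compact subsurface $Y\subset S^\circ$. The arcs miss $Y$, so $a$ vanishes on $H_1(Y)$. By injectivity $Y$ is a disc. Hence regions are discs without punctures. Each side joins a source to a sink, and outside the sporadic cases a bigon would exhibit an isotopy between two arcs, or between an arc and a boundary segment.
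\end{proof}

The points of $\cA(S)$ with given support form a relatively open convex polyhedron. By Lemma \ref{lem:fill} a support has finitely many enlargements, so $\cA(S)$ is a locally finite polyhedral complex.

Given $\mu$, take a vertical strip of width $w_i$ for each $\alpha_i$, and a half-plane for each boundary segment. Mark the point of height $0$ on each boundary line. Around each region, glue the resulting half-lines cyclically. This gives $\iota(\mu)\in F(S,a)$, with a zero of order $m-1$ for each region with $2m$ corners. Counting zeros,
\begin{equation}\label{eq:zeros}
\textstyle\sum_{\text{regions}}(m-1)=2g-2+d+n.
\end{equation}

We use the continuity property underlying all slit models \cite{Boedigheimer,Bianchi4}. A surface glued from finitely many strips and half-planes depends continuously on the widths and on the heights of the zeros. This remains true when a forest of saddle connections shrinks to points. Indeed, away from small discs around the zeros of the limit, nearby surfaces are identified with the limit by maps with dilatation tending to $1$; over these discs they are branched covers of a disc by a disc. In particular $\iota$ is continuous.

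\begin{prop}\label{prop:model}
The vertical foliation defines a homotopy equivalence $\nu\colon F(S,a)\to\cA(S)$ with homotopy inverse $\iota$.
\end{prop}
\begin{proof}
For $\omega\in F(S,a)$ the height $\operatorname{Im}\int\omega$ is single-valued and increases along vertical leaves. So no leaf is closed or recurrent, and the complement of the singular leaves consists of strips and half-planes \cite{Strebel}. The strips and their widths define $\nu(\omega)$. Regular leaves persist under perturbation and transverse measures vary continuously, so $\nu$ is continuous. Clearly $\nu\iota=\mathrm{id}$.

By Lemma \ref{lem:fill} the vertical saddle connections of $\omega$ form a forest. The deformation $\operatorname{Re}\omega+it\operatorname{Im}\omega$ stays in $F(S,a)$ for $t>0$. As $t\to0$ the zeros in each tree collide, and the limit is $\iota\nu(\omega)$. Hence $\iota\nu\simeq\mathrm{id}$.
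\end{proof}

\section{Factors of zeros}\label{sec:factors}
A region with $m$ source corners is a zero whose local monodromy is a long cycle in $\fS_m\geo$. An arc joining two of these corners is a transposition. A non-crossing forest of such arcs is, in a suitable order, a list of transpositions whose product is defined in $\fS_m\geo$ and divides the long cycle. In this section we cut and glue along such arcs, which corresponds to dividing and multiplying by such factors. We allow disconnected surfaces, each component being a real pair.

\subsection{Admissible systems}
\begin{defn}
A \emph{factor system} is a system $\sigma$ of arcs joining sources to sources, such that every component of $S\setminus\sigma$ contains a sink. The ends of $\sigma$ divide a neighbourhood of each source into \emph{sectors}.

Lift $\sigma$ to the universal cover $\tilde S$ of $S^\circ$. A \emph{placement} is a real function $x$ on the lifted arcs such that
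\begin{enumerate}
\item $x(\gamma\tilde\alpha)=x(\tilde\alpha)+a(\gamma)$ for every deck transformation $\gamma$;
\item $x$ is weakly increasing along the ends at each lifted source, read clockwise.
\end{enumerate}
Placements form a convex polyhedron $P_\sigma$. We call $\sigma$ \emph{admissible} if $P_\sigma\ne\emptyset$.
\end{defn}

A placement assigns an interval of $\R$ to each lifted sector; its length is the \emph{width} of the sector. The outermost sectors at a source on $\partial S$ get unbounded intervals. A puncture missed by $\sigma$ has one sector, whose width is the flux.

\begin{lem}\label{lem:strict}
An admissible system has a placement with all widths positive.
\end{lem}
\begin{proof}
Draw a directed graph close to $\sigma$, with a vertex on each arc and an edge running clockwise through each sector between two consecutive ends. The widths along a directed cycle $\gamma$ add up to $a(\gamma)$, so $a(\gamma)\ge0$. Choose a sector used by $\gamma$, and an arc from it to a sink avoiding $\sigma$. This arc has non-zero intersection number with $\gamma$. So $\gamma$ is non-zero in homology, and $a(\gamma)>0$. A finite system of difference inequalities with positive slack around every cycle has a strict solution.
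\end{proof}

\begin{defn}
For $\sigma$ admissible, $S_\sigma$ is obtained by cutting $S$ along $\sigma$ and collapsing to a point each component of the union of the two-sided copies of the arcs.
\end{defn}

The new points are sources: a new puncture has positive flux by Lemma \ref{lem:strict}. We have $S_\sigma^\circ=S^\circ\setminus\sigma$. Its first homology injects into that of $S^\circ$, since $S^\circ$ is recovered by attaching $1$-handles. So $S_\sigma$ is again a real pair, possibly disconnected. It has the same sinks and the same $d$. Cutting along one non-separating arc either lowers $b$ by $1$, or lowers $g$ by $1$ and raises $b$ by $1$.

\subsection{Cutting and gluing}
Let $\hA(S)$ be the space of pairs $(\mu,u)$, where $\mu\in\cA(S)$ and $u$ is a real function on the lifted regions that increases by $w_i$ when a lift of $\alpha_i$ is crossed from left to right. The function $u$ is equivariant as in (1) above, and unique up to a constant on each component. So $\hA(S)\to\cA(S)$ is a homotopy equivalence with a section. Thicken each arc to a band of leaves, and add an infinite band along each boundary segment. Then $u$ parametrises by $\R$ the leaves issuing from any lifted source.

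Let $x\in P_\sigma$ and $(\mu',u')\in\hA(S_\sigma)$, and regard $u'$ as an equivariant function over $S^\circ\setminus\sigma$ in $\tilde S$. A lifted source of $S_\sigma$ is made of consecutive sectors of $\sigma$, whose intervals tile $\R$. Let each leaf start in the sector whose interval contains its $u'$-value, and reglue along $\sigma$. Both sides of a lifted arc $\tilde\alpha$ receive the value $x(\tilde\alpha)$. So $u'$ extends equivariantly over $\tilde S$, and the resulting weighted system has class $a$. We obtain a piecewise linear map
\[
j\colon P_\sigma\times\hA(S_\sigma)\to\hA(S).
\]
Since $P_\sigma$ is convex, this gives a \emph{gluing map} $j_\sigma\colon\cA(S_\sigma)\to\cA(S)$, well defined up to homotopy.

\begin{nota}
For a factor system $\sigma$, let $U_\sigma\subset\cA(S)$ be the closed subcomplex of weighted systems disjoint from $\sigma$, and let $\hat U_\sigma$ be its preimage in $\hA(S)$.
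\end{nota}

\begin{lem}\label{lem:cut}
If $U_\sigma\ne\emptyset$, then $\sigma$ is admissible. For $\sigma$ admissible, the image of $j$ is $\hat U_\sigma$. If moreover $S_\sigma$ is connected and not sporadic, then cutting is a homotopy equivalence $c_\sigma\colon U_\sigma\to\cA(S_\sigma)$, and $j_\sigma c_\sigma$ is homotopic to the inclusion.
\end{lem}
\begin{proof}
Let $(\mu,u)\in\hat U_\sigma$. Each lifted arc of $\sigma$ lies in a region, so $u$ defines a placement. Regard $\mu$ as a weighted system on $S_\sigma$, merging parallel arcs and dropping those parallel to boundary segments. Its regions come from pieces of the old regions and inherit the function $u$; on a sporadic component we choose $u$ arbitrarily. Applying $j$ recovers $(\mu,u)$. If no component is sporadic there is no choice, and we have described a piecewise linear inverse of $j$. The last claim follows.
\end{proof}

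If $\tau\subset\sigma$, the remaining arcs form an admissible system $\sigma/\tau$ on $S_\tau$, with cut surface $S_\sigma$, and by construction
\begin{equation}\label{eq:compose}
j_\sigma\simeq j_\tau\circ j_{\sigma/\tau}.
\end{equation}
Conversely, let $\tau$ on $S$ and $\rho$ on $S_\tau$ be admissible, and choose placements. Move each end of $\rho$ into a sector of $\tau$ whose interval contains its value. This gives an admissible $\sigma\supset\tau$ with $\sigma/\tau=\rho$. Thus a composition of gluing maps is a gluing map.

\subsection{Standard moves and handles}
\begin{defn}
Two admissible systems are \emph{equivalent} if their unions with the sources have isotopic regular neighbourhoods, and their gluing maps are homotopic under the resulting identification of the cut surfaces.
\end{defn}

By \eqref{eq:compose}, replacing $\tau$ or $\sigma/\tau$ by an equivalent system replaces $\sigma$ by an equivalent system. We regard $\sigma$ as a graph whose vertices are all the sources. Equivalent systems have the same number of edges and of components.

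Suppose that in some placement a sector between two different arcs $\alpha,\beta$ has width $0$. Slide that end of $\alpha$ along $\beta$ to the other end of $\beta$, obtaining an arc $\alpha'$ with the same value as $\alpha$. For this placement, $\alpha,\beta,\alpha'$ bound a triangle inside one region of every glued system. Cutting along $\alpha,\beta$ or along $\alpha',\beta$ therefore has the same effect, and the two systems are equivalent. This parallels the standard move of \cite{Bianchi1}: two transpositions collide, and their product is factored differently. We call it a \emph{slide}.

\begin{defn}
A \emph{handle} is an admissible system of two loops $\alpha,\beta$ at one source whose ends alternate. The ends have values $x\le y\le x+\ell\le y+\ell'$, and $\ell,\ell'$ are the \emph{lengths}; at a puncture we first choose one sector to be the outer one. Several handles are \emph{separated} if they form an admissible system in which the four ends of each handle are consecutive.
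\end{defn}

Cutting along a handle lowers the genus by $1$ and does not change the sources. The lengths are the periods of two curves meeting once, so they are positive with irrational ratio. A \emph{tethered torus} is a one-holed torus in $S^\circ$ with an arc joining its boundary to a source. Every handle lies in a tethered torus, once its ends are drawn along the tether.

\begin{lem}\label{lem:shrink}
Every handle is equivalent to handles with arbitrarily small lengths, lying in the same tethered torus and in the same interval of values. Every tethered torus contains a handle.
\end{lem}
\begin{proof}
Decrease $y$. If $\ell>\ell'$, the second ends of $\alpha$ and $\beta$ meet, and sliding $\alpha$ along $\beta$ gives a handle with lengths $(\ell-\ell',\ell')$. If $\ell<\ell'$, the first ends meet, and sliding $\beta$ along $\alpha$ gives lengths $(\ell,\ell'-\ell)$. The ratio is irrational, so iterating makes both lengths tend to $0$.

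For the same reason, the homology of a tethered torus has a basis with two small positive periods. Mapping classes of the torus act transitively on bases of a given orientation. So this basis, suitably ordered, is represented by two loops with alternating ends, each oriented from its first end to its second. They are admissible, provided at a puncture that $\ell+\ell'$ is less than the flux.
\end{proof}

A small handle can be placed inside any sector of positive width at its source. Also, $\cA(S)$ is never empty: this follows from Lemma \ref{lem:RR} in genus $0$, and then by induction using $j_h$ for a handle $h$.

\begin{prop}\label{prop:extract}
Let $N\ge1$ and let $\sigma$ be admissible with
\[
|\sigma|\ge s(S)+s(S_\sigma)+2N-3.
\]
Then $\sigma$ is equivalent to a system containing $N$ separated handles.
\end{prop}
\begin{proof}
Let $c$ be the number of components of the graph $\sigma$. We first show, by induction on $|\sigma|$, that if no system equivalent to $\sigma$ contains a handle, then
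\begin{equation}\label{eq:planar}
|\sigma|\le s(S)+s(S_\sigma)-2c.
\end{equation}
For a forest this holds because $|\sigma|=s(S)-c$ and $s(S_\sigma)\ge c$.

Otherwise let $\tau\subset\sigma$ be an embedded cycle. If it has at least two edges, vary the value of one edge in $P_\tau$. In at least one direction one of its ends meets the end of a neighbouring edge, and a slide produces a shorter cycle. So, up to equivalence, $\sigma$ contains a loop $\alpha$. In $S_\alpha$ its source splits into two sources $v',v''$, and we may assume that $v'$ is a puncture.

Suppose that $\sigma/\alpha$ contains an embedded path from $v'$ to $v''$, and consider this path as a system on its own. The end of its first edge at the puncture $v'$ meets no obstacle. So we can move this edge until it meets the second one, and slide. Repeating, we get a single arc from $v'$ to $v''$. Together with $\alpha$ it forms a handle on $S$, a contradiction.

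Hence $\sigma/\alpha$ has $c+1$ components on $s(S)+1$ sources. No system equivalent to it contains a handle, since a handle on $S_\alpha$ could be shrunk and placed inside a sector of $\alpha$, giving a handle on $S$. The inductive hypothesis for $\sigma/\alpha$ is now exactly \eqref{eq:planar}.

As $c\ge1$, this proves the case $N=1$. For larger $N$, find one handle $h$ and apply induction to $\sigma/h$, using $s(S_h)=s(S)$. Then shrink all the handles and place them in disjoint intervals.
\end{proof}

\part{Connectivity}
\section{Resolutions by factors}\label{sec:resolutions}
In this section $(S,a)$ is a connected, non-sporadic real pair.

\begin{defn}
The simplicial complex $D_1$ consists of the non-separating admissible systems. The subcomplex $D_2$ consists of the admissible systems that form a forest in the graph whose vertices are the poles. For $\mu\in\cA(S)$, let $K_i(\mu)\subset D_i$ consist of the systems disjoint from $\mu$.
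\end{defn}

For $\sigma\in D_2$, the surface $S_\sigma$ has the same genus as $S$, and $b(S_\sigma)=b(S)-|\sigma|$.

\subsection{Factors of one differential}
\begin{lem}\label{lem:matroid}
Let $K$ be a finite, pure, shellable complex whose vertices are labelled by vectors, so that the labels of each facet have rank $r$. Then the subcomplex of linearly independent simplices is $(r-2)$-connected.
\end{lem}
\begin{proof}
The independence complex of a matroid of rank $r$ is $(r-2)$-connected \cite{Bjorner}. This settles the first facet of a shelling. The new faces of each later facet $\Phi$ are those containing a certain non-empty face $R$. If $R$ is dependent, nothing is added. Otherwise let $L$ be the independence complex of the contraction $\Phi/R$, which is $(r-|R|-2)$-connected. We attach the contractible complex $R*L$ along $\partial R*L$, which is $(r-3)$-connected. This preserves $(r-2)$-connectivity.
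\end{proof}

\begin{lem}\label{lem:K}
The complex $K_1(\mu)$ is $(2g-2)$-connected, and $K_2(\mu)$ is $(b-3)$-connected.
\end{lem}
\begin{proof}
Let $K$ be the complex of all systems of arcs joining sources and disjoint from $\mu$. It is the join, over the regions, of the complexes of non-crossing chords on $m$ points in convex position. Each factor is a simplex, or the join of a simplex with the boundary of a simplicial polytope \cite{Lee}. So $K$ is pure and shellable.

A facet connects all the source corners within each region. Any path between sources can be homotoped into such a facet, by pushing its crossings with $\mu$ to the source ends of the crossed arcs. Hence the classes $[\alpha]$ of every facet span the same subspace of $H^1(S^\circ;\R)$, which contains $H^1(\Sigma;\R)$. Their boundaries in the vector space on the poles span a subspace of rank $b-1$.

A system is non-separating exactly when its classes are independent, and is a forest on the poles exactly when their boundaries are independent. Such a system is admissible by Lemma \ref{lem:cut}. Now apply Lemma \ref{lem:matroid}.
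\end{proof}

\subsection{The complexes of all factors}
We use two known results. Let $Y$ be a compact, connected, oriented surface of genus $g$, and let $I\subset\partial Y$ be a non-empty finite union of disjoint open intervals.
\begin{itemize}
\item[(T1)] The complex $\TT(Y,I)$ of systems of disjoint one-holed tori tethered to $I$ is $\lfloor(g-3)/2\rfloor$-connected \cite{HV}; see \cite{Putman} for this formulation.
\item[(T2)] Given $m$ interior points of $Y$, the complex of systems of disjoint arcs from $I$ to distinct ones among these points is $(m-2)$-connected \cite[Proposition 7.2]{HW}.
\end{itemize}

\begin{prop}\label{prop:D}
Let $k\ge0$. If $g\ge2k+3$, then $D_1$ is $k$-connected. If $b\ge2k+4$, then $D_2$ is $k$-connected.
\end{prop}
\begin{proof}
By induction on $k$ it suffices to contract a simplicial map $f\colon\bS^k\to D_i$ from a combinatorial sphere. Draw the finitely many arcs in its image so that those spanning a simplex are disjoint. Fix a source $v$, blow it up to an interval or a circle, and choose there an interval $I$ missing these arcs.

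For $\sigma$ empty or in the image of $f$ we define below a $(k-|\sigma|)$-connected complex $L_\sigma$, with compatible maps $L_\sigma\to L_\tau$ for $\tau\subset\sigma$. We also assign an arc $\lambda(T)$ to each vertex $T$ of $L_\emptyset$, so that $\sigma\cup\lambda(\rho)$ is a simplex of $D_i$ for every simplex $\rho$ of $L_\sigma$.

This suffices, for the following reason. The dual cell $t^*$ of a simplex $t\subset\bS^k$ has boundary a sphere of dimension $k-\dim t-1\le k-|f(t)|$. By induction on $\dim t^*$ we can therefore construct compatible maps $t^*\to L_{f(t)}$. They assemble into $h\colon\bS^k\to L_\emptyset$, which is null-homotopic. The joins $t*t^*$ form a cylinder on $\bS^k$, and on it $f*\lambda h$ is a homotopy from $f$ to $\lambda h$.

For $D_1$, take $L_\sigma=\TT(S\setminus\sigma,I)$, blowing up the punctures. The genus of $S\setminus\sigma$ is at least $g-|\sigma|$, so (T1) gives the required connectivity. Choose for each $\sigma$ a placement with positive widths. Let $\eps>0$ be such that $g\eps$ is less than all these widths and all fluxes of source punctures. Let $\lambda(T)$ be one loop of a handle in $T$ with lengths less than $\eps$ (Lemma \ref{lem:shrink}). The loops of $\lambda(\rho)$ fit side by side in the sector of $\sigma$ containing $I$, so $\sigma\cup\lambda(\rho)$ is admissible. It is non-separating because the tori lie in $S\setminus\sigma$.

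For $D_2$, consider the poles that contain a source, are missed by $\sigma$, and do not contain $v$. There are at least $b-1-2|\sigma|$ of them. Collapse them to points, and let $L_\sigma$ be the complex in (T2) for $S\setminus\sigma$. Since $|\sigma|\le k+1$, we have $b-3-2|\sigma|\ge k-|\sigma|$. Let $\lambda(T)$ be any arc from $v$ to a source that collapses to $T$. Different choices differ only near the pole where $T$ ends, so they all avoid $\sigma$. Adding $\lambda(\rho)$ adds leaves to the forest $\sigma$, and we can place them in the sector containing $I$.
\end{proof}

\subsection{Generation by one factor}
\begin{prop}\label{prop:generate}
Let $k\ge0$. Let $D=D_1$ with $g\ge2k+3$, or $D=D_2$ with $b\ge2k+4$. Consider the spaces $\cA(S_\sigma)$ for $\sigma\in D$ with $1\le|\sigma|\le k+2$.
\begin{enumerate}
\item If they are all $k$-connected, then so is $\cA(S)$.
\item If $k\ge1$ and they are all $(k-1)$-connected, then so is $\cA(S)$, and $\pi_k\cA(S)$ is normally generated by the images of the maps $j_\alpha$, for $\alpha$ a vertex of $D$.
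\end{enumerate}
\end{prop}
\begin{proof}
Replace $D$ by its $(k+1)$-skeleton, which is $k$-connected by Proposition \ref{prop:D}. None of the $S_\sigma$ is sporadic, so $U_\sigma\simeq\cA(S_\sigma)$ by Lemma \ref{lem:cut}. Consider the subcomplex
\[
Z=\bigcup_{\sigma\in D}U_\sigma\times|\sigma|\ \subset\ \cA(S)\times|D|,
\]
where here $|\sigma|$ is the closed simplex. It is the homotopy colimit, over the cells of $\cA(S)$, of the $(k+1)$-skeleta of the complexes $K_i(\mu)$. These are $(k-1)$-connected by Lemma \ref{lem:K}, so the map $Z\to\cA(S)$ is $k$-connected. It therefore suffices to prove the assertions for $Z$.

The space $Z$ is also the homotopy colimit of the $U_\sigma$ over the simplices of $D$. If all $U_\sigma$ are $l$-connected, then $Z\to|D|$ is $(l+1)$-connected. This gives (1) and the first claim of (2). For $k=1$, van Kampen's theorem shows that the quotient of $\pi_1Z$ by the images of all $\pi_1U_\alpha$ is $\pi_1|D|=1$. For $k\ge2$, the spectral sequence of the homotopy colimit gives an exact sequence
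\[
\textstyle\bigoplus_\alpha H_k(U_\alpha)\to H_k(Z)\to H_k(D)=0,
\]
and we conclude by the Hurewicz theorem.
\end{proof}

\section{Handles kill spheres}\label{sec:handles}
\begin{prop}\label{prop:kill}
Let $k\ge0$ and $N=k+2$. Let $\sigma$ be a union of $N$ separated handles, and assume that $S'=S_\sigma$ has genus at least $2$. Then for every $f\colon\bS^k\to\cA(S')$ the map $j_\sigma f$ extends over the disc $\bD^{k+1}$.
\end{prop}

The proof occupies this section. Write the handles as $\{\alpha_i,\beta_i\}$, and let $S^+$ be the surface obtained by cutting along the $\alpha_i$ only. It is $S'$ with $N$ additional source punctures $x_1,\dots,x_N$, and $\beta_i$ is an arc from $x_i$ to a source $v_i$ of $S'$. The flux $\eps_i$ of $x_i$ is the length of $\alpha_i$. If $a'$ is the period class of $S'$, then that of $S^+$ is
\[
a^+=a'+\textstyle\sum_i\eps_i[\beta_i],
\]
since the two sides agree away from the $\beta_i$ and have the same fluxes at the $x_i$.

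Let $\beta=\{\beta_1,\dots,\beta_N\}$. By \eqref{eq:compose} it suffices to contract $j_\beta f$ in $\cA(S^+,a^+)$. By Lemma \ref{lem:shrink} we may make each $\eps_i$ as small as we like, independently of the others, without changing $S'$, $a'$ or the homotopy class of $j_\sigma$.

\subsection{The period equation}
Let $E$ and $\delta\colon E\to H:=H^1(\Sigma;\R)$ be as in Lemma \ref{lem:E} for $(S',a')$, and fix a Euclidean norm on $H$. Since $E$ is contractible, we can trivialise its universal curve smoothly, compatibly with poles and markings. Let $\tilde C_i$ be the universal cover of the space of ordered configurations of $i$ points in $S'^\circ$. A point $(\omega,x)\in E\times\tilde C_N$ then determines a Riemann surface marked by $S^+$.

On it, let $\theta_i$ be the real-normalised differential with simple poles of flux $1$ at $x_i$ and of flux $-1$ at the pole containing $v_i$. Put $A_i=[\theta_i]-[\beta_i]\in H$. By Riemann's bilinear relations, $A_i$ is, up to sign and Poincar\'e duality, the functional that integrates harmonic $1$-forms along $\beta_i$. The harmonic representatives for two complex structures differ by exact forms. Hence
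\[
A_i(\omega,x)=\lambda_i(x_i)+R_i(\omega,x_i).
\]
Here $R_i$ is a smooth function on $E\times\Sigma$. The function $\lambda_i$ is a fixed map from the universal cover of $\Sigma$ to $H$, and deck transformations translate it by the elements of the full lattice $H^1(\Sigma;\Z)$.

For small $\eps_i$, the differential $\omega+\sum\eps_i\theta_i$ belongs to $F(S^+,a^+)$ precisely when
\begin{equation}\label{eq:period}
\delta(\omega)+\textstyle\sum_i\eps_i\lambda_i(x_i)+\sum_i\eps_iR_i(\omega,x_i)=0.
\end{equation}

Lift $f$ to $\hA(S')$ and choose a placement of $\beta$ with the $\beta_i$ on distinct leaves. On the surface $\iota f(t)$, mark the point of height $-1$ on the leaf issuing from $v_i$ with the value of $\beta_i$. This defines $x^0\colon\bS^k\to\tilde C_N$, such that the downward ray from the $i$th point represents $\beta_i$.

Extend $\iota f$ to $G\colon\bD^{k+1}\to E$. Note that $\delta G=0$ on $\bS^k$. Choose a connection for the submersion $\delta$. By compactness there are $\eta>0$ and a map $\Psi(t,w)\in E$, defined for $t\in\bD^{k+1}$ and $w\in H$ with $|w|\le2\eta$, such that
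\[
\Psi(t,0)=G(t),\qquad\delta\Psi(t,w)=\delta G(t)+w.
\]
There is also a constant $C$ bounding all the functions $R_i(\Psi(t,w),\cdot)$ and their Lipschitz constants in $w$. None of these data depends on the $\eps_i$.

\subsection{Moving the small poles}
\begin{lem}\label{lem:move}
If $\eps_1,\dots,\eps_N$ are chosen successively small enough, then $x^0$ extends to a map $x\colon\bD^{k+1}\to\tilde C_N$ with
\[
\big|\delta G(t)+\textstyle\sum_i\eps_i\lambda_i(x_i(t))\big|\le\eta\qquad\text{for all }t.
\]
\end{lem}
\begin{proof}
Take the barycentric subdivision of a fine triangulation of $\bD^{k+1}$, and let $\chi_z$ be the barycentric coordinate of the vertex $z$. We may assume that $\sum_z\chi_z\,\delta G(z)$ is within $\eta/2$ of $\delta G$. Only interior vertices contribute to this sum. Give colour $i$ to the barycentres of the $(i-1)$-simplices. There are $k+2=N$ colours, and vertices of the same colour have disjoint open stars. The $i$th pole will account for the vertices of colour $i$.

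Suppose that $\eps_1,\dots,\eps_{i-1}$ and $(x_1,\dots,x_{i-1})\colon\bD^{k+1}\to\tilde C_{i-1}$ have been chosen. The fibres of $\tilde C_i\to\tilde C_{i-1}$ are universal covers of punctured surfaces, hence contractible. So the boundary values of the $i$th point extend to some $x_i'$. By isotopy extension there is a continuous family of compactly supported homeomorphisms $\phi_t$ of $S'^\circ$, with $\phi_0=\mathrm{id}$, taking $(x_1,\dots,x_{i-1},x_i')(0)$ to $(x_1,\dots,x_{i-1},x_i')(t)$. By compactness, their lifts to the universal cover of $\Sigma$ change $\lambda_i$ by a bounded amount.

Let $Y=S'^\circ\setminus\{x_1(0),\dots,x_{i-1}(0)\}$, and fix finitely many loops in $Y$ at $x_i'(0)$ generating $H_1(\Sigma;\Z)$. By concatenating them and their inverses, we can make $\lambda_i$ follow any straight segment starting at $0\in H$, with an error bounded independently of the segment. For each interior vertex $z$ of colour $i$, choose in this way a path $\gamma_z\colon[0,1]\to Y$ along which $\lambda_i$ follows $r\mapsto-r\,\delta G(z)/\eps_i$. Put
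\[
x_i(t)=\phi_t\big(\gamma_z(\chi_z(t))\big)
\]
on the open star of $z$, and $x_i=x_i'$ outside these stars. This is a continuous map to $\tilde C_i$ with the right boundary values. It satisfies
\[
\Big|\eps_i\lambda_i(x_i(t))+\sum_{z\text{ of colour }i}\chi_z(t)\,\delta G(z)\Big|\le C_i\eps_i,
\]
where $C_i$ depends on the earlier choices but not on $\eps_i$. Now require $C_i\eps_i\le\eta/2N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kill}}
Choose the $\eps_i$ as in Lemma \ref{lem:move}, and with $C\sum\eps_i<\min(\eta,1/2)$. For $\omega=\Psi(t,w)$ and $x=x(t)$, equation \eqref{eq:period} becomes
\[
w=-\delta G(t)-\textstyle\sum_i\eps_i\lambda_i(x_i(t))-\sum_i\eps_iR_i(\Psi(t,w),x_i(t)).
\]
The right hand side is a contraction of the ball $|w|\le2\eta$. Its fixed point $w(t)$ is continuous in $t$, so we obtain a map $\bD^{k+1}\to F(S^+,a^+)$. Let $f_\eps$ be its restriction to $\bS^k$. Then $\nu f_\eps$ is null-homotopic, and it remains to show that $\nu f_\eps\simeq j_\beta f$ for small $\eps$.

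On $\bS^k$ we have $\delta G=0$ and $x=x^0$, so $w(t)=O(\sum\eps_i)$. Thus, as the $\eps_i$ tend to $0$, the differentials $f_\eps(t)$ converge to $\iota f(t)$ away from the poles, uniformly in $t$. Near $x_i$, after rescaling by $\eps_i$, they converge to a uniform upward flow with one point source. This flow has one simple zero, just below the source. One of its two incoming separatrices comes from the source, and the other comes from below. For $f_\eps(t)$ the latter follows the downward ray to $v_i$, since it meets no other zero or pole below that height.

The two separatrices together represent $\beta_i$, and they avoid all strips. So $\nu f_\eps$ takes values in $U_\beta$. Moreover every strip of $\iota f(t)$ persists with almost the same width, and the other strips have small total width. Hence $c_\beta\nu f_\eps$ converges uniformly to $f$. Sufficiently close maps from a sphere to a locally finite polyhedron are homotopic. By Lemma \ref{lem:cut}, for small $\eps$,
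\[
\nu f_\eps\simeq j_\beta c_\beta\nu f_\eps\simeq j_\beta f.
\]
This last smallness condition involves only $f$, $x^0$ and $\Psi$, so it can be imposed before Lemma \ref{lem:move} is applied.\qed

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{Poles of large total order}
\begin{prop}\label{prop:larged}
If $(S,a)$ is a real pair with $d\ge6k+6$, then $F(S,a)$ is $k$-connected.
\end{prop}
\begin{proof}
We work with $\cA(S)$, by Proposition \ref{prop:model}, and use induction on $2g+b$. Cutting along a non-separating admissible system lowers this number and preserves $d$. So if $g\ge2k+3$ or $b\ge2k+4$, Proposition \ref{prop:generate}(1) applies. Otherwise $n_\partial\le b\le2k+3$, so $d-n_\partial\ge4k+3\ge2g-1$, and Lemma \ref{lem:RR} applies.
\end{proof}

\subsection{Connectedness}
\begin{lem}\label{lem:meets}
If $d-n_\partial<2g-1$, then every component of $\cA(S)$ meets the image of $j_h$ for some handle $h$.
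\end{lem}
\begin{proof}
Let $\mu\in\cA(S)$. In each region choose a non-crossing spanning tree on the source corners, i.e.\ a maximal factorisation of the zero. Let $\sigma$ be the union of these trees. By \eqref{eq:zeros}, $|\sigma|=2g-2+d+n$.

Each tree cuts its region into pieces with exactly one sink corner. So each component of $S\setminus\sigma$ is a neighbourhood of one sink, and contributes one source to $S_\sigma$. Thus $s(S)+s(S_\sigma)$ is the total number of sources and sinks of $S$, which is $2d+n-n_\partial$. The hypothesis gives $|\sigma|\ge s(S)+s(S_\sigma)-1$. By Lemma \ref{lem:cut} the component of $\mu$ meets the image of $j_\sigma$. Now apply Proposition \ref{prop:extract} with $N=1$, and \eqref{eq:compose}.
\end{proof}

\begin{lem}\label{lem:constant}
Let $g\ge3$, and let $\phi$ be a locally constant function on $\cA(S)$. If $\phi\circ j_h$ is constant for every handle $h$, then $\phi$ is constant.
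\end{lem}
\begin{proof}
By Lemmas \ref{lem:RR} and \ref{lem:meets}, it suffices to show that the value $\phi(h)$ of $\phi\circ j_h$ does not depend on $h$. Suppose that $h,h'$ lie in disjoint tethered tori. After shrinking they are separated. Then $j_{h\cup h'}$ has non-empty domain and factors through both $j_h$ and $j_{h'}$, so $\phi(h)=\phi(h')$.

Blow up the punctures, and let $I$ consist of one interval at each source. By (T1), the complex $\TT(S,I)$ is connected, and it has an edge. Each of its vertices contains a handle, and each handle lies in one of its vertices. Two handles in the same vertex can both be compared with a handle in an adjacent vertex. The claim follows.
\end{proof}

\begin{thm}\label{thm:connected}
Let $p$ be an injective complex period class. If $g\ge4$ or $d\ge6$, then $F(S,p)$ is connected.
\end{thm}
\begin{proof}
First let $p=a$ be real. By Proposition \ref{prop:larged} we may assume $g\ge4$. Let $\phi$ be a locally constant function on $\cA(S)$, and let $h$ be a handle. For any handle $h'$ on $S_h$, the map $j_hj_{h'}$ is homotopic to the gluing map of two separated handles. By Proposition \ref{prop:kill} with $k=0$, the function $\phi j_hj_{h'}$ is constant. Lemma \ref{lem:constant} for $S_h$ shows that $\phi j_h$ is constant, and Lemma \ref{lem:constant} for $S$ shows that $\phi$ is constant. So $\cA(S)$ is connected and non-empty.

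Now let $p$ be complex. Rotating differentials and their directions continuously gives homeomorphisms $F(S,p)\cong F(S,e^{i\vartheta}p)$. For all but countably many $\vartheta$ the real part of $e^{i\vartheta}p$ is injective. So we may assume that $a=\operatorname{Re}p$ is injective.

For $\mu=\sum w_l\alpha_l\in\cA(S,a)$ and real numbers $y_l$, build $\iota(\mu,y)$ like $\iota(\mu)$, but put the zero on the right side of the $l$th strip at height $y_l$ above the zero on its left side. Its period class is $a+i\sum y_l[\alpha_l]$. By Lemma \ref{lem:fill} the $[\alpha_l]$ span $H^1(S^\circ;\R)$. Fix a scalar product on this space. There is then a unique $\xi$, depending continuously on $\mu$, such that
\[
\textstyle\sum_lw_l\langle\xi,[\alpha_l]\rangle[\alpha_l]=\operatorname{Im}p.
\]
Put $y_l(\mu)=w_l\langle\xi,[\alpha_l]\rangle$, which tends to $0$ with $w_l$. Then $\mu\mapsto\iota(\mu,y(\mu))$ is a continuous map $\cA(S,a)\to F(S,p)$, with connected and non-empty image.

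Let $\omega_0,\omega_1\in F(S,p)$. By the choice of $\vartheta$ we may also assume that neither has a vertical saddle connection. A cylinder or a minimal component of the vertical foliation would be bounded by such connections. So each $\omega_r$ consists of strips and half-planes \cite{Strebel}, and has the form $\iota(\mu_r,y^r)$. Linear interpolation between $y^r$ and $y(\mu_r)$ joins it, within $F(S,p)$, to the image above.
\end{proof}

\subsection{Higher connectivity}
\begin{thm}\label{thm:high}
If $(S,a)$ is a real pair with $g\ge10(k+1)(k+2)$, then $F(S,a)$ is $k$-connected.
\end{thm}
\begin{proof}
We use induction on $k$. The case $k=0$ is contained in Theorem \ref{thm:connected}, so let $k\ge1$. By Proposition \ref{prop:larged} we may assume $d\le6k+5$. Cutting along simplices of $D_2$ preserves the genus and lowers $b$. So, by Proposition \ref{prop:generate}(1) and induction on $b$, we may assume $b\le2k+4$.

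Put $M=18k+19$. We apply Proposition \ref{prop:generate}(2) $M$ times in succession: first to $S$, then to each of the surfaces $S_\alpha$, and so on. At each step we use $D_2$ if the current surface has $b=2k+4$, and $D_1$ otherwise. In this way $b$ never exceeds $2k+4$. Each arc lowers the genus by at most $1$, so every surface whose connectivity is needed has genus at least
\[
g-(M-1)-(k+2)=g-19k-20\ge10k(k+1).
\]
By induction its model is $(k-1)$-connected. The genus also stays above $2k+3$, so the proposition applies at each step.

It follows that $\cA(S)$ is $(k-1)$-connected, and that $\pi_k\cA(S)$ is normally generated by the images of gluing maps $j_\sigma$ with $|\sigma|=M$ and $b(S_\sigma)\le2k+4$. Both $S$ and $S_\sigma$ have at most $(6k+5)+(2k+4)=8k+9$ sources, and
\[
M=2(8k+9)+2(k+2)-3.
\]
By Proposition \ref{prop:extract} and \eqref{eq:compose}, $j_\sigma$ factors up to homotopy through the gluing map of $k+2$ separated handles. The latter is trivial on $\pi_k$ by Proposition \ref{prop:kill}. Hence $\pi_k\cA(S)=0$, and we conclude by Proposition \ref{prop:model}.
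\end{proof}

\subsection{Consequences for the leaves}\label{subsec:leaves}
\begin{proof}[Proof of Corollary \ref{cor:C}]
The mapping class group of $S$, fixing marked points and punctures, acts properly discontinuously on marked differentials. As $p$ is injective, its stabiliser is $\cI(S)$. This subgroup acts freely, since a non-trivial automorphism of a curve of genus $\ge2$ acts non-trivially on homology. So $F(S,p)\to L$ is a regular covering with group $\cI(S)$. Theorem \ref{thm:A} shows that $L$ is connected and that the monodromy is surjective. If $F(S,p)$ is $k$-connected, then the classifying map $L\to B\cI(S)$ is $(k+1)$-connected. The other claims thus follow from Theorem \ref{thm:B}.
\end{proof}

\appendix
\section{A brief discussion on the hypotheses}\label{sec:appendix}
Some restriction on the genus is necessary in Theorem \ref{thm:A}. Take $g=1$, one double pole, and an injective real class $a$. Every marked elliptic curve carries exactly one differential of this type with periods $a$. The direction at the pole can be lifted to $\cT(S)$ in $\Z$ many ways, so $F(S,a)$ is a disjoint union of infinitely many discs. We have not decided the cases $g=2,3$ in general, and we do not expect the quadratic bound in Theorem \ref{thm:B} to be sharp.

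Injectivity is used in three places. It makes regions into discs (Lemma \ref{lem:fill}), it provides placements with positive widths (Lemma \ref{lem:strict}), and it lets handles shrink (Lemma \ref{lem:shrink}). It requires the residues to satisfy no rational relation other than the residue theorem. In particular, differentials of the second kind are covered only when there is a single pole.

For complex periods, a vertical leaf can be trapped in a subsurface of finite area. This can be avoided for finitely many differentials by a rotation, which is enough for Theorem \ref{thm:A}, but not for a whole sphere of them. For holomorphic differentials every leaf is trapped, and the model of Section \ref{sec:model} is not available.

\end{document}
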